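\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cV}{\mathcal V}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[An invariance principle without compactness]{An invariance principle without compactness:\\ soliton resolution for aggregation-diffusion equations}
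\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the long-time behaviour of the Wasserstein gradient flow $\partial_t\rho=\Delta\rho^m+\nabla\cdot(\rho\nabla W*\rho)$ on $\R^d$, $d\ge3$, when diffusion dominates at large scales: $1<m<2$ and $|\nabla W(x)|\lesssim|x|^{-k-1}$ at infinity with $k>d(m-1)$. The kernel is even and otherwise arbitrary. No sign, radial symmetry or smallness is assumed. We prove that every bounded solution is asymptotically, in $L^1$, a finite sum of stationary states plus one Barenblatt solution of fixed mass. If the kernel has a radial attractive tail with algebraic or exponential decay, at most one stationary state survives. Applications include the Keller--Segel system with degradation and swarming models with Morse potentials.
\end{abstract}
\maketitle

\section{Introduction}

The aim of this paper is to find what replaces the LaSalle invariance principle for a class of gradient flows whose trajectories need not be relatively compact. In finite dimensions, the principle says that a bounded solution of $\dot x=-\nabla E(x)$ approaches the set of critical points of $E$. Carrillo, Gvalani and Wu \cite{CGW23} proved its counterpart in the space of probability measures. If the energy and its slope are lower semicontinuous and the trajectory is tight, then the trajectory approaches the set of stationary states. On the whole space and without a confining potential, tightness is the difficult hypothesis. For the aggregation-diffusion equation it is checked in \cite{CGW23} only for radial data.

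Let us introduce that equation. For $m>1$ and an even kernel $W$, the Wasserstein gradient flow of
\[
E(\rho)=\frac1{m-1}\int\rho^m\dd x+\frac12\iint W(x-y)\rho(x)\rho(y)\dd x\dd y
\]
is
\begin{equation}\label{eq:AD}
\partial_t\rho=\Delta\rho^m+\nabla\cdot(\rho\,\nabla W*\rho)\qquad\text{in }\R^d\times(0,\infty).
\end{equation}
Suppose that $W$ decays like $|x|^{-k}$, and spread a unit mass over a large length $L$. The first term of $E$ is of order $L^{-d(m-1)}$. The second is at most of order $L^{-\min\{k,d\}}$, up to a logarithm. Hence, if
\begin{equation}\label{eq:range}
d(m-1)<\min\{k,d\},
\end{equation}
dilute mass should ignore the interaction and spread, while concentrated mass can form stationary clusters \cite{Bed11b}. Tightness is then false in general. We show that for $d\ge3$ these two behaviours account for all of the mass:
\begin{equation}\label{eq:informal}
\rho(t)=\sum_{i=1}^N Q_i(\cdot-x_i)+\cB_{M_\infty}(t)+o(1)\quad\text{in }L^1(\R^d)\text{ as }t\to\infty .
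\end{equation}
Here $\cB_{M_\infty}$ is the Barenblatt solution of the porous medium equation with a fixed mass $M_\infty$. The $Q_i$ are stationary states, bounded in number, and the $x_i$ are far apart. Both may depend on time. In the theory of dispersive equations such a statement is called a soliton resolution; compare \cite{Tao07}. The kernels covered include the following, to which we return in Section~\ref{sec:examples}.
\begin{enumerate}
\item The Bessel potential, which gives the Keller--Segel system with degradation of the chemical.
\item Repulsive-attractive swarming potentials, such as the Morse potential.
\item Kernels of finite range, with any sign pattern and any anisotropy.
\end{enumerate}

Earlier results describe one of the two terms in \eqref{eq:informal} at a time. Bedrossian proved convergence to the Barenblatt solution for small data when $m\le2-2/d$ \cite{Bed11a}, and for sufficiently spread out data when $m=2-2/d$ \cite{Bed15}. For linear diffusion and regular bounded kernels there are no clusters, and large solutions converge to the heat kernel \cite{CGYZ23,KS26}. Convergence to a stationary state has been obtained for attractive radial kernels in settings where no mass escapes: for radial solutions \cite{KY12}, for the logarithmic kernel in the plane \cite{CHVY19}, and on the line \cite{Shu21}. When $1<m<2$, both spreading and equilibration are seen numerically \cite{BFH14}, and stationary states need not be unique even for attractive kernels \cite{DYY22}. Related decompositions are known for semilinear heat equations \cite{Fei97,BJP02} and for the planar Keller--Segel equation at critical mass \cite{BC26}. We know of no published large-data result for \eqref{eq:AD} that treats general kernels in the range \eqref{eq:range}.

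Local compactness produces the states $Q_i$ in the usual way \cite{Lio84}. The difficulty lies with the remaining mass. For a general kernel a cluster may emit mass, split, or move. Energy dissipation bounds its displacement only by $t^{1/2}$, which is much larger than the Barenblatt length. We must therefore exclude that clusters travel through the dilute mass and keep rearranging it. The main step, Proposition~\ref{prop:slow}, shows that clusters move no faster than $t^\gamma$ for any $\gamma>1/(k+2)$. It rests on two facts. Internal forces do not move a centre of mass, so an isolated cluster is displaced only by the pressure around it and by the tail of $W$. In dimension $d\ge3$, this pressure drives mass off to infinity, and the total mass is finite. We then show that dilute mass is not recaptured. Finally we identify its profile by a one-sided version of the entropy method of \cite{CT00,Ott01}, which does not see the clusters.

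The result has limits. It does not cover $d\le2$, or the regime opposite to \eqref{eq:range}, which contains the exponents $m\ge2$ considered in \cite{CGW23}. Like the classical invariance principle, it gives no rate and does not select the $Q_i$ among the stationary states.

Section~\ref{sec:prelim} contains the assumptions and the main results, Theorems~\ref{thm:main} and~\ref{thm:one}. They are proved in Section~\ref{sec:proof} and applied in Section~\ref{sec:examples}. Appendix~\ref{app:chain} justifies the chain rule that we use, and Appendix~\ref{app:barrier} constructs two families of subharmonic test functions.

\section{Preliminaries and the main results}\label{sec:prelim}

Throughout the paper $d\ge3$ and $1<m<2$. We write
\[
n=d(m-1),\qquad\beta=\frac1{n+2},\qquad m'=\frac m{m-1},\qquad p(\sigma)=m'\sigma^{m-1}.
\]
Open balls are denoted by $B_r(x)$, and $B_r=B_r(0)$. The Hausdorff distance is $d_H$, and $\dist(x,\emptyset)=\infty$.

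\begin{assumption}\label{ass:W}
The kernel $W\in W^{1,1}_{\rm loc}(\R^d)$ is even, and there are $k>n$ and $C_W$ such that $|\nabla W(x)|\le C_W|x|^{-k-1}$ for $|x|\ge1$.
\end{assumption}

This assumption is always in force. It implies that $W$ has a limit at infinity. We normalise the limit to be zero, so that $|W(x)|\le C|x|^{-k}$ for $|x|\ge1$. The next assumption is used only in Theorem~\ref{thm:one}. It places no restriction on $W$ at bounded distances.

\begin{assumption}\label{ass:att}
Outside some ball, $\nabla W(x)=\omega(|x|)\,x/|x|$ with $\omega>0$, and one of the following holds:
\begin{enumerate}
\item[(P)] $\omega(s)\ge c\,s^{-k-1}$ for large $s$, where $c>0$ and $k$ is as in Assumption~\ref{ass:W};
\item[(E)] $s^{-1}\log\omega(s)\to-\kappa$ as $s\to\infty$, for some $\kappa\in(0,\infty)$.
\end{enumerate}
\end{assumption}

\begin{defn}[Solution]\label{def:sol}
A \emph{solution} is a curve of probability densities $\rho\in C([0,\infty);L^1(\R^d))\cap L^\infty(\R^d\times(0,\infty))$, with $\rho^m\in L^2_{\rm loc}((0,\infty);H^1(\R^d))$, that satisfies \eqref{eq:AD} in distributions and has finite total dissipation:
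\begin{equation}\label{eq:diss}
\int_0^\infty\!\!\int\rho|v|^2\dd x\dd t<\infty,\qquad\text{where}\quad \rho v=\rho b-\nabla\rho^m,\quad b=-\nabla W*\rho .
\end{equation}
\end{defn}

\begin{remark}
The energy is bounded on uniformly bounded probability densities. Hence \eqref{eq:diss} follows from the energy dissipation inequality, and it holds for bounded gradient flow solutions in the sense of \cite{AGS08}. If $\nabla W$ is bounded, then so is $b$, and solutions with bounded data stay uniformly bounded \cite{KZ18}. For singular kernels boundedness is a hypothesis, since blow-up may occur. We need neither uniqueness nor any moment of $\rho$. Other total masses reduce to mass one by rescaling $t$ and $W$.
\end{remark}

\begin{defn}[Stationary state]
We denote by $\cE$ the set of bounded continuous functions $Q\ge0$ with $0<\int Q\le1$ and $\nabla Q^m=-Q\,\nabla W*Q$ in distributions.
\end{defn}

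For $A\ge0$ let
\[
V(y)=\tfrac\beta2|y|^2,\qquad \cG_A(y)=p^{-1}\big((A-V(y))_+\big).
\]
The Barenblatt solution of mass $M\ge0$ is $\cB_M(x,t)=t^{-d\beta}\cG_A(xt^{-\beta})$, where $A$ is fixed by $\int\cG_A=M$. We can now state the main results.

\begin{theorem}\label{thm:main}
Let $\rho$ be a solution. There are $M_\infty\in[0,1]$ and $N_*\in\N$ with the following property. Every sequence of times tending to infinity has a subsequence $(t_j)$ for which there are $0\le N\le N_*$, states $Q_1,\dots,Q_N\in\cE$, and points $x_j^i$ with $|x_j^i-x_j^l|\to\infty$ for $i\ne l$, such that
\begin{equation}\label{eq:main}
\rho(t_j)-\cB_{M_\infty}(t_j)-\sum_{i=1}^NQ_i(\cdot-x_j^i)\longrightarrow0\quad\text{in }L^1(\R^d)\cap L^\infty(\R^d).
\end{equation}
Moreover, $|x^i_j|=o(t_j^\gamma)$ for every $\gamma>1/(k+2)$.
\end{theorem}

The number $M_\infty$ does not depend on the sequence. Thus the total mass of the $Q_i$ is always $1-M_\infty$, and the $L^1$ distance from $\rho(t)-\cB_{M_\infty}(t)$ to the set of sums of at most $N_*$ stationary states tends to zero as $t\to\infty$.

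\begin{theorem}\label{thm:one}
If Assumption~\ref{ass:att} also holds, then $N\le1$ in Theorem~\ref{thm:main}. Thus either $\|\rho(t)-\cB_1(t)\|_{L^1}\to0$, or there are points $x(t)$ such that the functions $(\rho-\cB_{M_\infty})(x(t)+\cdot\,,t)$ are relatively compact in $L^1$ as $t\to\infty$, and all their limits are stationary states of mass $1-M_\infty$.
\end{theorem}

\begin{remark}
The condition $k>n$ cannot be relaxed to $k\ge n$. For the Newtonian kernel and $m=2-2/d$ one has $k=n$. Below the critical mass there are then spreading self-similar solutions whose profile is not the Barenblatt profile \cite{BCL09}.
\end{remark}

From now on we fix a solution $\rho$. Constants may depend on $d$, $m$, $W$, $\|\rho\|_{L^\infty}$ and on fixed exponents. We use three tools.

The first is regularity. A bounded nonnegative weak solution of $\partial_t\rho=\Delta\rho^m-\nabla\cdot(\rho b)$ with $b\in L^\infty$ satisfies interior H\"older estimates that depend only on $d$, $m$, $\|\rho\|_{L^\infty}$ and $\|b\|_{L^\infty}$ \cite{KZ18,HZ19}. Our $b$ is bounded, so $\rho$ is uniformly H\"older continuous on $\R^d\times[1,\infty)$.

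The second is the symmetrised weak formulation. Since $\nabla W$ is odd, for bounded $\phi$ that are $C^{1,1}$ in $x$ and Lipschitz in $t$,
\begin{equation}\label{eq:weak}
\ddt\int\phi\rho=\int\rho\,\partial_t\phi+\int\rho^m\Delta\phi-\frac12\iint\big(\nabla\phi(x)-\nabla\phi(y)\big)\cdot\nabla W(x-y)\,\rho(x)\rho(y).
\end{equation}

The third expresses \eqref{eq:range} as an inequality. Put $J(z)=|z||\nabla W(z)|$.

\begin{lemma}\label{lem:small}
There is a function $\eps(\delta)$, tending to $0$ as $\delta\to0$, such that
\[
\iint J(x-y)f(x)f(y)\le\eps(\delta)\int f^m\qquad\text{whenever }0\le f\le\delta\text{ and }\int f\le1 .
\]
There is $\delta_*>0$ such that $\|Q\|_{L^\infty}\ge2\delta_*$ for all $Q\in\cE$.
\end{lemma}

\begin{proof}
Choose $\bar k\in(n,\min\{k,d\})$. Then $J\le J\mathbf 1_{B_1}+C|z|^{-\bar k}$, and $J\mathbf 1_{B_1}\in L^1$. By the inequalities of Young, Hardy--Littlewood--Sobolev and H\"older, the double integral is at most $C\int f^2+C\int f^{1+\bar k/d}$. Both exponents exceed $m$, which gives the first claim.

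Next, test the equation for $Q\in\cE$ with $x\,\zeta(x/R)$, where $\zeta$ is a cutoff, and let $R\to\infty$. This gives
\begin{equation}\label{eq:virial}
d\int Q^m=\frac12\iint(x-y)\cdot\nabla W(x-y)\,Q(x)Q(y).
\end{equation}
By the first claim, this is impossible if $\|Q\|_{L^\infty}$ is small.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

We first locate the clusters and bound their motion. We then study the remaining mass and prove the two theorems.

\subsection{The clusters}
For $t\ge1$ define the compact set
\[
Z(t)=\{x:\rho(x,t)\ge\delta_*\}.
\]
By H\"older continuity there is $M_*>0$ such that
\begin{equation}\label{eq:Mstar}
\int_{B_1(x)}\rho(t)\ge M_*\qquad\text{for all }x\in Z(t).
\end{equation}
Hence $Z(t)$ contains at most $N_*=\lfloor1/M_*\rfloor$ points at mutual distances at least $2$. In particular, it is covered by at most $N_*$ balls of radius $2$ centred in $Z(t)$. Part (a) of the next lemma is a local form of the argument of \cite{CGW23}.

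\begin{lemma}\label{lem:local}
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $t_j\to\infty$ and $x_j\in\R^d$, then a subsequence of $\rho(x_j+\cdot\,,t_j+\cdot)$ converges locally uniformly on $\R^d\times\R$ to a time-independent $Q\in\cE\cup\{0\}$.
\item For every $\delta>0$ there is $r_\delta$ such that, for all large $t$, we have $\rho(x,t)\le\delta$ whenever $\dist(x,Z(t))\ge r_\delta$.
\item Either $Z(t)$ is empty for all large $t$, or it is nonempty for all large $t$. In the second case there is $r_*$ with the following property: for each $\Theta>0$, we have $d_H(Z(t),Z(t'))\le r_*$ whenever $|t-t'|\le\Theta$ and $t$ is large enough.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A subsequence converges locally uniformly by H\"older continuity. The translated drifts converge too, because $\nabla W$ is locally integrable and vanishes at infinity. By \eqref{eq:diss}, the translates of $\rho v$ tend to zero in $L^1_{\rm loc}$. We pass to the limit in $\partial_t\rho=-\nabla\cdot(\rho v)$ and in $\rho v=\rho b-\nabla\rho^m$.

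(b) Otherwise there are $t_j\to\infty$ and $x_j$ with $\rho(x_j,t_j)>\delta$ and $\dist(x_j,Z(t_j))\to\infty$. The limit in (a) is then nonzero and bounded by $\delta_*$. This contradicts Lemma~\ref{lem:small}.

(c) By (a), $\sup_{|t'-t|\le\Theta}\|\rho(t')-\rho(t)\|_{L^\infty}\to0$ as $t\to\infty$. For large $t$, every $x\in Z(t')$ therefore has $\rho(x,t)>\delta_*/2$. Apply (b) with $\delta=\delta_*/2$, and then exchange $t$ and $t'$.
\end{proof}

\subsection{The clusters move slowly}
For a nonempty closed set $\Omega$ and $r\ge1$, put
\begin{equation}\label{eq:w}
D=\dist(\cdot,\Omega),\qquad w=r^{-2}\min\big\{(D/r)^k,\,(D/r)^{-5/2}\big\}.
\end{equation}
The next lemma controls the last term of \eqref{eq:weak}. The weight $w$ vanishes to order $k$ on $\Omega$, so we need no information about $\rho$ inside $\Omega$ beyond its mass and its boundedness.

\begin{lemma}\label{lem:collar}
Suppose that, at a given time, $\rho\le\delta$ outside $\Omega$. If $|\nabla^2\phi|\le w$, then
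\[
\iint_{(\Omega\times\Omega)^c}|\nabla\phi(x)-\nabla\phi(y)|\,|\nabla W(x-y)|\,\rho(x)\rho(y)\le C\eps(\delta)\int w\rho^m+\frac C{r^{k+2}}\int_{\Omega^c}\frac{\rho}{(1+D/r)^{k}} .
\]
\end{lemma}

\begin{proof}
By symmetry we may restrict to $D(x)\ge D(y)$, so that $x\notin\Omega$. Take a Whitney decomposition of $\Omega^c$ into cubes $\mathcal C$ \cite[Chapter VI]{Ste70}. The enlarged cubes $\mathcal C^*=\frac98\mathcal C$ lie in $\Omega^c$ and have bounded overlap, and $w$ is comparable to a constant on each of them. There is $c=c(d)>0$ such that $x\in\mathcal C$ and $|x-y|\le cD(x)$ imply $y\in\mathcal C^*$. By Lemma~\ref{lem:small} with $f=\rho\mathbf 1_{\mathcal C^*}$, these pairs contribute at most
\[
\sum_{\mathcal C}\Big(\sup_{\mathcal C^*}w\Big)\,\eps(\delta)\int_{\mathcal C^*}\rho^m\le C\eps(\delta)\int w\rho^m .
\]

Now let $z=x-y$ satisfy $|z|>cD(x)$. Then $D\le C|z|$ on the segment $[x,y]$, so
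\[
|\nabla\phi(x)-\nabla\phi(y)|\,|\nabla W(z)|\le Cr^{-2}\min\{1,(|z|/r)^k\}\,J(z).
\]
For $|z|\ge1$ this is at most $Cr^{-2}(r+|z|)^{-k}\le Cr^{-k-2}(1+D(x)/r)^{-k}$. For $|z|\le1$ it is at most $Cr^{-k-2}J(z)$, and in this case $D(x)\le C$. We integrate in $y$, using $\int\rho=1$ in the first case, and $\rho\in L^\infty$ and $J\in L^1(B_1)$ in the second.
\end{proof}

We shall apply the lemma to the following test function, constructed in Lemma~\ref{lem:B1}. There is $\Lambda\ge8$ with this property. Let $z_1,\dots,z_N$, with $N\le N_*$, have mutual distances at least $\Lambda r$, and let $\Omega=\bigcup_i\overline{B_r(z_i)}$. Then there is a function $\chi=\chi(x;z_1,\dots,z_N)$ with values in $[0,1]$, vanishing on $\Omega$, such that
\begin{equation}\label{eq:chi}
\Delta\chi\ge cw,\qquad|\nabla^2\chi|\le Cw,\qquad|\nabla_{z_i}\chi|\le CDw,\qquad1-\chi\le C(1+D/r)^{-1/2}.
\end{equation}

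\begin{proposition}\label{prop:slow}
Suppose that $Z(t)\ne\emptyset$ for large $t$, and let $1/(k+2)<\gamma<\beta$. There is $T_0$ such that
\begin{equation}\label{eq:slow}
d_H(Z(t),Z(t'))\le r_*+|t-t'|^\gamma\qquad\text{for all }t,t'\ge T_0 .
\end{equation}
\end{proposition}

\begin{proof}
We argue by contradiction and rescale at the smallest scale where \eqref{eq:slow} fails, as in blow-up proofs of H\"older estimates \cite{Sim97}.

\smallskip\noindent\textit{Step 1: The rescaled limit.}
Suppose that for every $j$ some pair of times in $[j,\infty)$ violates \eqref{eq:slow}. Let $\Theta_j'$ be the infimum of $|t-t'|$ over such pairs. By Lemma~\ref{lem:local}(c), $\Theta_j'\to\infty$. Choose a violating pair $t_j<t_j+\Theta_j$ in $[j,\infty)$ with $\Theta_j<2\Theta_j'$, and set
\[
R_j=\Theta_j^\gamma,\qquad Z_j(\tau)=R_j^{-1}Z(t_j+\Theta_j\tau),\qquad\tau\in[0,1].
\]
Both halves of any subinterval of $[t_j,t_j+\Theta_j]$ are shorter than $\Theta'_j$. Therefore
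\[
d_H(Z_j(\tau),Z_j(\tau'))\le2r_*/R_j+2|\tau-\tau'|^\gamma,\qquad d_H(Z_j(0),Z_j(1))>1 .
\]
After passing to a subsequence, all the sets $Z_j(\tau)$ lie in finitely many balls of fixed radius whose centres $y_j^a$ diverge from each other. By the Arzel\`a--Ascoli theorem, along a further subsequence, the part of $Z_j(\tau)-y_j^a$ coming from the $a$-th ball converges in $d_H$, uniformly in $\tau$, to a set $Z^a(\tau)$. The maps $Z^a$ are continuous, and at least one of them is not constant. By \eqref{eq:Mstar}, the total number of points $\sum_a\#Z^a(\tau)$ is at most $N_*$.

Let $N$ be the maximum of this number, and let $O\subset[0,1]$ be the set where it is attained. The number is lower semicontinuous, so $O$ is relatively open. Each point of $O$ has a neighbourhood $I$, a compact interval, on which the sets $Z^a$ consist of $N$ continuous paths in total, and paths with the same index $a$ do not meet.

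We shall show that these paths are constant. Then the $Z^a$ are constant on each component of $O$, and by continuity on its closure. That closure therefore lies in $O$. Hence $O=[0,1]$ and all the $Z^a$ are constant, which is a contradiction.

\smallskip\noindent\textit{Step 2: A bound on the pressure around the clusters.}
Fix $\eta>0$ so small that paths with the same index stay at distance more than $2\Lambda\eta$ on $I$. Approximate each path within $\eta/4$ by a smooth one, and return to the original variables. Write $r=\eta R_j$, $\Theta=\Theta_j$ and $I_j=t_j+\Theta I$. For large $j$ we obtain smooth curves $z_1(t),\dots,z_N(t)$ on $I_j$ such that
\[
|z_i-z_l|\ge\Lambda r\quad(i\neq l),\qquad|\dot z_i|\le C_\eta\frac r\Theta,\qquad Z(t)\subset\bigcup_iB_{r/2}(z_i(t)),
\]
and each of these balls meets $Z(t)$. Since $n+2<1/\gamma<k+2$,
\begin{equation}\label{eq:scales}
r^{n+2}/\Theta\to0\qquad\text{and}\qquad\Theta/r^{k+2}\to0\qquad\text{as }j\to\infty.
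\end{equation}
Define $\Omega$, $D$, $w$ and $\chi$ from the points $z_i(t)$. By Lemma~\ref{lem:local}(b), $\rho\to0$ uniformly outside $\Omega$. Pairs in $\Omega\times\Omega$ do not contribute to \eqref{eq:weak} for $\phi=\chi$. So Lemma~\ref{lem:collar} and \eqref{eq:chi} give, for large $j$,
\[
\ddt\int\chi\rho\ge\frac c2\int w\rho^m-\frac C{r^{k+2}}-C\mathcal R,\qquad\mathcal R=C_\eta\frac r\Theta\int Dw\rho .
\]
We split $\mathcal R$ at $D=Kr$, where $K\ge1$, and use Young's inequality on the inner part. For any fixed $\lambda>0$,
\[
\mathcal R\le\frac{C_\eta}{K^{3/2}\Theta}+\frac{C_\eta Kr^2}\Theta\int_{\{D\le Kr\}}w\rho
\le\frac{C_\eta}{K^{3/2}\Theta}+\lambda\int w\rho^m+\frac{C_{\eta,K,\lambda}}\Theta\Big(\frac{r^{n+2}}\Theta\Big)^{\frac1{m-1}} .
\]
Take $\lambda$ small and integrate over $I_j$, recalling that $0\le\int\chi\rho\le1$. Let $j\to\infty$ and then $K\to\infty$. By \eqref{eq:scales},
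\begin{equation}\label{eq:pressure}
\limsup_{j\to\infty}\int_{I_j}\Big(\int w\rho^m+\mathcal R\Big)\dd t\le C,
\end{equation}
where $C$ does not depend on $\eta$.

\smallskip\noindent\textit{Step 3: The centres of mass.}
Fix $i$ and a cutoff $\zeta\in C_c^\infty(B_3;[0,1])$ equal to $1$ on $B_2$. Put
\[
\phi^0=\zeta\Big(\frac{x-z_i(t)}r\Big),\qquad\phi^1=\frac{x-z_i(t)}r\,\phi^0,\qquad M=\int\phi^0\rho,\qquad P=\int\phi^1\rho .
\]
Then $M\ge M_*$ and $|P|\le3$. The Hessians of $\phi^0$ and $\phi^1$ are supported in $\{2r\le|x-z_i|\le3r\}$, so they are bounded by $Cw$. In \eqref{eq:weak}, pairs in the same ball of $\Omega$ contribute nothing, because $\phi^0$ and $\phi^1$ are affine there. Pairs in different balls contribute at most $Cr^{-k-2}$. All other pairs are covered by Lemma~\ref{lem:collar}. Finally,
\[
\partial_t\phi^1=-\frac{\dot z_i}r\phi^0+\frac{x-z_i}r\,\partial_t\phi^0,\qquad\int\rho\,|\partial_t\phi^0|\le C\mathcal R .
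\]
Hence, by \eqref{eq:scales} and \eqref{eq:pressure},
\[
\dot M=e_0,\qquad\dot P=-M\frac{\dot z_i}r+e_1,\qquad\limsup_{j\to\infty}\int_{I_j}(|e_0|+|e_1|)\dd t\le C .
\]
It follows that
\[
\ddt\Big(\frac{z_i}r+\frac PM\Big)=\frac{e_1}M-\frac{Pe_0}{M^2},
\]
so $z_i$ oscillates by at most $Cr=C\eta R_j$ on $I_j$. The corresponding limit path oscillates by at most $C\eta$ on $I$. Since $\eta$ is arbitrarily small, the path is constant.
\end{proof}

\subsection{The dilute mass}
Assumption~\ref{ass:W} remains true when $k$ is decreased within $(n,\infty)$. In this subsection we may therefore suppose that $n<k<d$. We set
\[
\mu=1+k/d\in(m,2)
\]
and fix $\gamma\in(1/(k+2),\beta)$. The first lemma bounds the drift away from the clusters.

\begin{lemma}\label{lem:drift}
There are $\delta_0>0$ and $C$ with the following property. Let $Y\subset\R^d$ be closed, let $I\subset[1,\infty)$ be a bounded interval, and suppose that $\rho\le\delta_0$ on $Y^c\times I$. Then for all $s\ge1$,
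\[
\int_I\int_{\{\dist(x,Y)\ge s\}}\rho^{2-\mu}|b|^2\le C\big(1+|I|s^{-k-2}\big).
\]
\end{lemma}

\begin{proof}
Put
\[
a=\mu+\frac2d,\qquad q=\frac{d+k+2}{k+1},\qquad\vartheta=\frac{k+1}{d+1}.
\]
Then $\vartheta q\in(1,2)$, and
\begin{equation}\label{eq:exponents}
\frac{2-\mu}a+\frac2q=1,\qquad\frac{1-\mu/2}a+\frac12=\frac1{\vartheta q}.
\end{equation}

\smallskip\noindent\textit{Step 1: A functional inequality.}
We claim that if $0\le g\le1$ and $\int g\le1$, then
\begin{equation}\label{eq:key}
\int g^a+\int|\nabla W*g|^q\le C\int|\nabla g^{\mu/2}|^2 .
\end{equation}
The bound on $\int g^a=\int g^\mu g^{2/d}$ follows from the inequalities of H\"older and Sobolev. Since $|\nabla g|=\frac2\mu g^{1-\mu/2}|\nabla g^{\mu/2}|$, the second identity in \eqref{eq:exponents} gives $|\nabla g|^{\vartheta q}\le C(g^a+|\nabla g^{\mu/2}|^2)$. It thus suffices to show that $\int|\nabla W*g|^q\le C\int|\nabla g|^{\vartheta q}$.

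Write $W=W_0+W_1$, with $W_0\in W^{1,1}(\R^d)$ and $|W_1|+|x||\nabla W_1|\le C|x|^{-k}$. The function $\nabla W_0*g=W_0*\nabla g$ is bounded, and its $L^{\vartheta q}$ norm is at most $C\|\nabla g\|_{L^{\vartheta q}}$. This settles $W_0$. For $W_1$ we use Hedberg's argument \cite{Hed72}. Cut $W_1$ smoothly at a radius $R$, and move the derivative onto $g$ in the inner part. With $\mathcal M$ the Hardy--Littlewood maximal operator, this gives
\[
|\nabla W_1*g|\le CR^{d-k}\mathcal M|\nabla g|+CR^{-k-1}.
\]
Optimising in $R$ yields $|\nabla W_1*g|\le C(\mathcal M|\nabla g|)^\vartheta$. As $\vartheta q>1$, the maximal inequality proves \eqref{eq:key}.

\smallskip\noindent\textit{Step 2: Iteration.}
Write $D=\dist(\cdot,Y)$ and
\[
X(s)=\int_I\int_{\{D\ge s\}}(\rho^a+|b|^q).
\]
By \eqref{eq:exponents}, $\rho^{2-\mu}|b|^2\le\rho^a+|b|^q$, so it is enough to bound $X$. Since $\nabla W\in L^1+L^q$, we have $X(s)\le C|I|$.

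Let $\zeta$ be an $s^{-1}$-Lipschitz cutoff that vanishes on $\{D\le s\}$ and equals $1$ on $\{D\ge2s\}$. Let $\nu=\mu-m>0$. The chain rule of Appendix~\ref{app:chain} gives
\[
\ddt\int\frac{\zeta^2\rho^{1+\nu}}{1+\nu}=\int(\rho b-\nabla\rho^m)\cdot\nabla(\zeta^2\rho^\nu)
\le\int\Big(-c\,\zeta^2|\nabla\rho^{\mu/2}|^2+C\zeta^2\rho^{2\nu}\rho^{2-\mu}|b|^2+C|\nabla\zeta|^2\rho^\mu\Big).
\]
For every $\lambda>0$ we have $s^{-2}\rho^\mu\le\lambda\rho^a+C_\lambda s^{-k-2}\rho$. Hence $g=\zeta^{2/\mu}\rho$ satisfies
\[
\int_I\int|\nabla g^{\mu/2}|^2\le C+C(\delta_0^{2\nu}+\lambda)X(s)+C_\lambda|I|s^{-k-2}.
\]
On $\{D\ge3s\}$ we have $\rho=g$ and
\[
|b|\le|\nabla W*g|+C\big(|z|^{-k-1}\mathbf 1_{\{|z|\ge s\}}\big)*\rho .
\]
The $q$-th power of the last term has integral at most $Cs^{-k-2}$. We use \eqref{eq:key} and take $\delta_0$ and $\lambda$ small, to get
\[
X(3s)\le\tfrac12\,3^{-k-2}X(s)+C\big(1+|I|s^{-k-2}\big)\qquad\text{for }s\ge1 .
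\]
Iterating from $s\in[1,3]$, where $X(s)\le C|I|$, proves the lemma.
\end{proof}

We combine this with Proposition~\ref{prop:slow}. Given a large time $t_0$, choose a set $Y_0\subset Z(t_0)$ of at most $N_*$ points with $Z(t_0)\subset Y_0+B_2$. It may be empty. Given also a large number $\tau_1$, introduce the shifted time
\[
\tau=t-t_0+\tau_1,\qquad t\ge t_0 .
\]
By Proposition~\ref{prop:slow} and Lemma~\ref{lem:local}(b), $\rho\le\delta_0$ wherever $\dist(x,Y_0)\ge2\tau^\gamma$. This holds as soon as $t_0$ and $\tau_1$ exceed fixed thresholds. Apply Lemma~\ref{lem:drift} on $\{S\le\tau\le2S\}$, with $Y=\{\dist(\cdot,Y_0)\le3S^\gamma\}$ and $s=S^\gamma$. Since $\gamma(k+2)>1$, we obtain
\begin{equation}\label{eq:dyadic}
\int_{\{S\le\tau\le2S\}}\int_{\{\dist(x,Y_0)\ge4\tau^\gamma\}}\rho^{2-\mu}|b|^2\dd x\dd t\le C\qquad\text{for all }S\ge\tau_1,
\end{equation}
with $C$ independent of $t_0$, $\tau_1$ and $S$. We fix a smooth function $\zeta_0:\R^d\to[0,1]$ that vanishes on $B_4$ and equals $1$ outside $B_5$.

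The next lemma shows that mass which is far from the clusters at a late time is not recaptured. Much later, it is found at the Barenblatt scales of length and density.

\begin{lemma}\label{lem:escape}
Let $t_j\to\infty$ and $M\ge0$ satisfy
\begin{equation}\label{eq:far}
\liminf_{j\to\infty}\int_{\{\dist(x,Z(t_j))\ge R\}}\rho(t_j)\ge M\qquad\text{for every }R>0 .
\end{equation}
Then for every $\eps>0$ there is $K$ such that, for all large $T$,
\[
\int_{\{|x|\le KT^\beta\}}\min\{\rho(T),KT^{-d\beta}\}\ge M-\eps .
\]
\end{lemma}

\begin{proof}
We follow a truncated mass from time $t_0$ to time $T$. Let $S=T-t_0+\tau_1$, so that $\tau$ runs over $[\tau_1,S]$.

\smallskip\noindent\textit{Step 1: The truncation.}
Since $\gamma<\beta$ and $d>2$, we have $dm\beta-(d-2)\gamma>1$. Fix $\sigma>0$ so small that $\beta'=\beta-\sigma/d$ satisfies
\begin{equation}\label{eq:sigma}
dm\beta'-(d-2)\gamma>1,\qquad\beta'>\gamma,\qquad\sigma(m-1)<2\beta .
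\end{equation}
The truncation level is
\[
\delta(\tau)=\lambda(\tau)\,\tau^{-d\beta},\qquad\lambda(\tau)=\min\{\tau,\tau_1S/\tau\}^\sigma .
\]
Thus $\delta\le\tau^{-d\beta'}$, $|\dot\delta|\le C\delta/\tau$, and $\lambda(\tau_1)=\lambda(S)=\tau_1^\sigma$.

Let $F\in C^{1,1}$ be given by $F(s)=s$ on $[0,1]$, $F''=-1$ on $(1,2)$, and $F=3/2$ on $[2,\infty)$. For $L\ge1$ put
\[
\xi(x,t)=\Big(1-\zeta_0\Big(\frac x{LS^\beta}\Big)\Big)\prod_{y\in Y_0}\zeta_0\Big(\frac{x-y}{\tau^\gamma}\Big),\qquad\Gamma(t)=\int\xi^2\,\delta F(\rho/\delta).
\]

\smallskip\noindent\textit{Step 2: A differential inequality.}
Let $\bar\rho=\min\{\rho,2\delta\}$ and $u=\min\{(\rho/\delta-1)_+,1\}$. Then $F'(\rho/\delta)=1-u$, and $0\le\partial_\delta[\delta F(\rho/\delta)]\le2u$. By the chain rule,
\[
\dot\Gamma\ge-2\int\bar\rho\,|\partial_t\xi|-\frac{C\delta}\tau\int\xi^2u+\int(\nabla\rho^m-\rho b)\cdot\big(\xi^2\nabla u-(1-u)\nabla\xi^2\big).
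\]
We bound the terms using
\[
e(t)=\int\bar\rho\,|\partial_t\xi|+\int\bar\rho^m\big(|\nabla\xi|^2+|\Delta\xi|\big)+\int_{\{\rho\le2\delta\}}\xi^2\rho^{2-m}|b|^2 .
\]
First, $\nabla\rho^m\cdot\nabla u\ge\delta^m|\nabla u|^2$. Second, $(1-u)\nabla\rho^m$ is the gradient of a function of $\rho$ lying between $0$ and $\bar\rho^m$. After an integration by parts, its contribution is at least $-Ce$. Third, by Young's inequality, the two terms containing $b$ contribute at least $-\frac12\delta^m\int\xi^2|\nabla u|^2-Ce$.

For the remaining term we use $|\{u>0\}|\le1/\delta$ and the inequalities of H\"older and Sobolev:
\[
\frac{C\delta}\tau\int\xi u\le\frac C\tau\,\delta^{\frac12-\frac1d}\|\nabla(\xi u)\|_{L^2}
\le\frac{\delta^m}4\|\nabla(\xi u)\|_{L^2}^2+\frac C{\tau^2}\,\delta^{-\frac{n+2}d}.
\]
As $\delta^mu^2\le\bar\rho^m$, the first term on the right is at most $\frac12\delta^m\int\xi^2|\nabla u|^2+e$. Altogether,
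\[
\dot\Gamma\ge-Ce(t)-C\tau^{-1}\lambda^{-1/(d\beta)} .
\]

\smallskip\noindent\textit{Step 3: Summing the errors.}
The integral of $\tau^{-1}\lambda^{-1/(d\beta)}$ over $[\tau_1,S]$ is at most $C\tau_1^{-c}$ for some $c>0$. The cutoffs around $Y_0$ contribute at most
\[
C\delta\,\tau^{d\gamma-1}+C\delta^m\tau^{(d-2)\gamma}
\]
to $e$. By \eqref{eq:sigma}, this also has integral at most $C\tau_1^{-c}$. On $\{\rho\le2\delta\}$ we have $\rho^{2-m}\le C\tau^{-d\beta'(\mu-m)}\rho^{2-\mu}$. Summing \eqref{eq:dyadic} over dyadic intervals therefore gives the same bound for the last term of $e$. Since $1-n\beta=2\beta$, the outer cutoff contributes at most
\[
\frac C{L^2S^{2\beta}}\int_{\tau_1}^S\delta^{m-1}\dd\tau\le\frac{C(\tau_1S)^{\sigma(m-1)}}{L^2S^{2\beta}}\int_0^S\tau^{-n\beta-\sigma(m-1)}\dd\tau\le\frac{C\tau_1^{\sigma(m-1)}}{L^2}.
\]
All constants are independent of $t_0$, $T$, $\tau_1$ and $L$. Choose $\tau_1$, and then $L$, so large that $\Gamma(T)\ge\Gamma(t_0)-\eps/3$.

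The level $\delta(\tau_1)$ and the radius $5\tau_1^\gamma$ are now fixed. By \eqref{eq:far} and Lemma~\ref{lem:local}(b), we can take $t_0=t_j$ so large that the set where $\rho(t_0)\le\delta(\tau_1)$ and $\dist(x,Y_0)\ge5\tau_1^\gamma$ carries mass at least $M-\eps/3$. Then $\Gamma(t_0)\ge M-2\eps/3$ for all large $T$. Finally,
\[
\Gamma(T)\le\int_{\{|x|\le5LS^\beta\}}\min\{\rho(T),2\tau_1^\sigma S^{-d\beta}\},
\]
and $S/T\to1$ as $T\to\infty$.
\end{proof}

\begin{lemma}\label{lem:baren}
If \eqref{eq:far} holds for one sequence $t_j\to\infty$, then $\int(\cB_M(t)-\rho(t))_+\to0$ as $t\to\infty$.
\end{lemma}

\begin{proof}
We may assume $M>0$. In the variables $y=xt^{-\beta}$ and $s=\log t$, the function $g=t^{d\beta}\rho$ solves
\[
\partial_sg=\nabla\cdot\big(g\nabla(p(g)+V)\big)-\nabla\cdot(g\tilde b),\qquad\tilde b=t^{1-\beta}b .
\]

\smallskip\noindent\textit{Step 1: One-sided entropies.}
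For $A>0$ define
\[
\Psi_A(g,y)=\int_g^\infty\big(A-V(y)-p(\sigma)\big)_+\dd\sigma,\qquad H_A(s)=\int\zeta^2\Psi_A(g,y)\dd y,
\]
where $\zeta=\zeta_0(y/\varrho)$ and $\varrho=2e^{-(\beta-\gamma)s}$. The function $\Psi_A$ is bounded and continuous, has compact support in $y$, and is positive exactly when $g<\cG_A(y)$. So, along any sequence of times tending to infinity,
\begin{equation}\label{eq:equiv}
H_A\to0\quad\Longleftrightarrow\quad\int(\cG_A-g)_+\to0 .
\end{equation}

Let $h=(A-V-p(g))_+=-\partial_g\Psi_A$. On $\{h>0\}$ the flux equals $g(\nabla h+\tilde b)$, and both $g$ and $h$ are bounded by a constant $C_A$. The chain rule and Young's inequality give
\begin{align*}
H_A'&=\int\Psi_A\,\partial_s\zeta^2-\int g(\nabla h+\tilde b)\cdot\nabla(\zeta^2h)\\
&\le-\frac12\int\zeta^2g|\nabla h|^2+C_A\varrho^{d-2}+C_A\int\zeta^2g^{2-\mu}|\tilde b|^2 .
\end{align*}
The term $\varrho^{d-2}$ is integrable in $s$. In the original variables, the time integral of the last term is at most
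\[
C_A\int t^{1-(k+2)\beta}\int_{\{|x|\ge8t^\gamma\}}\rho^{2-\mu}|b|^2\dd x\dd t .
\]
Since $(k+2)\beta>1$, this converges at infinity by \eqref{eq:dyadic}, used with any fixed $t_0$ and $\tau_1$. Consequently, for every $A$,
\begin{equation}\label{eq:HA}
\lim_{s\to\infty}H_A(s)\ \text{exists},\qquad\int^\infty\!\!\int\zeta^2g|\nabla h|^2\dd y\dd s<\infty .
\end{equation}

\smallskip\noindent\textit{Step 2: The profile.}
Let $0<\eps<M$ and take $K$ from Lemma~\ref{lem:escape}. Choose $A$ so large that $\cG_A\ge K$ on $B_K$. By \eqref{eq:HA} there are $s_l\to\infty$ along which $\int\zeta^2g|\nabla h|^2\to0$. For large $l$, the functions $G_l=\min\{g(s_l),\cG_A\}$ have mass at least $M-\eps$. They satisfy
\[
\nabla G_l^m+G_l\nabla V=-G_l\nabla h\longrightarrow0\quad\text{in }L^2_{\rm loc}(\R^d\setminus\{0\}).
\]
By Rellich's theorem and dominated convergence, a subsequence converges in $L^1$ to some $G\le\cG_A$ with $\nabla G^m=-G\nabla V$ away from the origin. In particular $G^m$ is Lipschitz.

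On a component of $\{G>0\}$, the function $p(G)+V$ equals a constant $A'$. That component lies in the ball $\{V<A'\}$ and has no boundary point inside it, so it is the whole ball. There is thus only one component, and $G=\cG_{A'}$.

It follows that $\int(\cG_{A'}-g(s_l))_+\to0$. By \eqref{eq:equiv} and \eqref{eq:HA}, applied with $A'$, we conclude that $\int(\cG_{A'}-g(s))_+\to0$ as $s\to\infty$. Since $\int\cG_{A'}\ge M-\eps$ and the profiles are ordered,
\[
\limsup_{t\to\infty}\int(\cB_M(t)-\rho(t))_+\le\eps. \qedhere
\]
\end{proof}

\subsection{The resolution}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $t_j\to\infty$. Along a subsequence, there are $N\le N_*$ mutually diverging sequences $x_j^i\in Z(t_j)$ such that $Z(t_j)$ stays within a bounded distance of $\{x_j^1,\dots,x_j^N\}$. By Lemma~\ref{lem:local}(a), we may also assume that $\rho(x_j^i+\cdot\,,t_j)\to Q_i\in\cE$ locally uniformly. Put
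\[
M=1-\sum_i\int Q_i,\qquad U_{j,R}=\bigcup_iB_R(x_j^i).
\]
Then
\begin{equation}\label{eq:outside}
\lim_{j\to\infty}\int_{U_{j,R}^c}\rho(t_j)=1-\sum_i\int_{B_R}Q_i ,
\end{equation}
and the right-hand side decreases to $M$ as $R\to\infty$. Hence $M\ge0$ and \eqref{eq:far} holds. Lemma~\ref{lem:baren} gives $\int(\cB_M(t)-\rho(t))_+\to0$ as $t\to\infty$.

Suppose that another sequence leads to a number $M'$. Then $\int(\cB_{M'}(t_j)-\rho(t_j))_+\to0$ along our sequence as well. Since $\cB_{M'}(t_j)\to0$ uniformly, \eqref{eq:outside} gives $M'\le M$. By symmetry $M'=M$, and we call this value $M_\infty$.

Let $\Sigma_j=\cB_{M_\infty}(t_j)+\sum_iQ_i(\cdot-x_j^i)$. On $U_{j,R}$, the difference $\Sigma_j-\rho(t_j)$ tends to zero in $L^1$. On the complement,
\[
\limsup_{j\to\infty}\int_{U_{j,R}^c}(\Sigma_j-\rho(t_j))_+\le\sum_i\int_{B_R^c}Q_i .
\]
Thus $\int(\Sigma_j-\rho(t_j))_+\to0$. Both functions have mass one, so \eqref{eq:main} holds in $L^1$.

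The functions $\rho(t_j)-\sum_iQ_i(\cdot-x_j^i)$ are uniformly H\"older continuous and tend to zero in $L^2$, so they tend to zero uniformly. This gives \eqref{eq:main} in $L^\infty$. The bound on $x_j^i$ follows from Proposition~\ref{prop:slow}, with the original value of $k$.
\end{proof}

The points $x_j^i$ were chosen in $Z(t_j)$. An argument by contradiction therefore gives the following consequence of \eqref{eq:main}:
\begin{equation}\label{eq:nomiddle}
\lim_{R\to\infty}\ \limsup_{t\to\infty}\int_{\{\dist(x,Z(t))\ge R\}}|\rho(t)-\cB_{M_\infty}(t)|=0 .
\end{equation}

\subsection{Attractive tails}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
Let $N$ be the largest integer for which there are times $t_j\to\infty$ and $N$ mutually diverging sequences of points of $Z(t_j)$. It suffices to show that $N\le1$. The rest of the statement then follows from Theorem~\ref{thm:main}, with any choice of $x(t)\in Z(t)$.

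Suppose that $N\ge2$. By maximality there is $R_0$ such that, for large $t$, the set $Z(t)$ contains no $N+1$ points at mutual distances greater than $R_0$. So if $N$ points of $Z(t)$ are at mutual distances greater than $R_0$, then all of $Z(t)$ is within $R_0$ of them. Define
\[
\ell(t)=\max\Big\{\min_{i\ne l}|z_i-z_l|:z_1,\dots,z_N\in Z(t)\Big\}.
\]
This function is unbounded. By Proposition~\ref{prop:slow} it is locally bounded for large $t$, and $\ell(t)=o(t^\beta)$. By Lemma~\ref{lem:local}(c), it changes by at most $2r_*$ on late time intervals of unit length.

We fix some constants. In case (P), let $\theta=1/\Lambda$. In case (E), choose $\kappa'\in(2\kappa,m'\kappa)$, which is possible because $m<2$, and then choose $\theta\in(\kappa/\kappa',1/2)$. Put $c_1=(1-2\theta)/2$, and take $0<\eta\le\frac1{10}\min\{\theta,c_1\}$. In case (E) we also require
\begin{equation}\label{eq:eta}
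\kappa'(\theta-3\eta)>\kappa(1+5\eta).
\end{equation}

\smallskip\noindent\textit{Step 1: One stage of the motion.}
Consider any times $t_j\to\infty$ with $s=\ell(t_j)\to\infty$, and let $z_1,\dots,z_N$ attain the maximum in $\ell(t_j)$. We omit the index $j$ from $s$ and $z_i$. Along a subsequence, the indices split into \emph{groups}, so that $|z_i-z_l|/s$ is bounded within a group and tends to infinity between groups. At least one group has two members. Let
\[
t_j'=\inf\Big\{t\ge t_j:Z(t)\not\subset\bigcup_iB_{\eta s}(z_i)\Big\}\in(t_j,\infty].
\]
By Lemma~\ref{lem:local}(c), for finite $t\in[t_j,t_j']$ the balls $B_{2\eta s}(z_i)$ cover $Z(t)$, and each of them meets it. Below, $o(1)$ refers to $j\to\infty$ and is uniform in such $t$. Set
\[
B^i=B_{\theta s}(z_i),\qquad\Omega=\bigcup_i\overline{B^i},\qquad\bar\omega=\inf\{\omega(\sigma):s/2\le\sigma\le(1+5\eta)s\}.
\]
Let $\zeta_i=\zeta((x-z_i)/s)$, where $\zeta\in C_c^\infty(B_{1/2};[0,1])$ equals $1$ near $\overline{B_\theta}$. Let $\phi$ be $\zeta_i$ or a component of $\zeta_i\,(x-z_i)/s$. We claim that
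\begin{equation}\label{eq:force}
\begin{gathered}
\ddt\int\phi\rho=-\sum_{l\ne i}\iint_{B^i\times B^l}\nabla\phi(x)\cdot\nabla W(x-y)\,\rho(x)\rho(y)+e(t),\\
\int_{t_j}^t|e|\le o(1)\Big(1+(t-t_j)\frac{\bar\omega}s\Big).
\end{gathered}
\end{equation}
The displayed sum is the contribution of $\Omega\times\Omega$ to \eqref{eq:weak}. We must bound the pressure term and the other pairs.

\smallskip\noindent\textit{Step 2: Proof of \eqref{eq:force} in case \textup{(P)}.}
Take $w$ and $\chi$ as in \eqref{eq:w} and \eqref{eq:chi}, with $r=\theta s$. Since $s=o(t_j^\beta)$, the mass of $\cB_{M_\infty}(t)$ on any ball of radius $O(s)$ is $o(1)$. Together with \eqref{eq:nomiddle}, this gives
\begin{equation}\label{eq:flat}
\int\chi\rho(t)=M_\infty+o(1),
\end{equation}
and also $\int_{\Omega^c}\rho\,(1+D/r)^{-k}=o(1)$. By Lemma~\ref{lem:local}(b), $\rho=o(1)$ outside $\Omega$. Since $s^{-k-2}\le C\bar\omega/s$, the right-hand side in Lemma~\ref{lem:collar} is therefore at most $o(1)(\int w\rho^m+\bar\omega/s)$. Applying \eqref{eq:weak} to $\chi$ and using \eqref{eq:flat}, we find
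\begin{equation}\label{eq:smallpressure}
\int_{t_j}^t\!\int w\rho^m\le o(1)\Big(1+(t-t_j)\frac{\bar\omega}s\Big).
\end{equation}
As $|\nabla^2\phi|\le Cw$, a second use of Lemma~\ref{lem:collar} proves \eqref{eq:force}.

\smallskip\noindent\textit{Step 3: Proof of \eqref{eq:force} in case \textup{(E)}.}
Put $\varrho(x)=\min_i|x-z_i|$, and use instead the weight
\begin{equation}\label{eq:wexp}
w=s^{-2}e^{-\kappa'(\theta s-\varrho)_+}(1+\varrho/s)^{-5/2}.
\end{equation}
Lemma~\ref{lem:B2} provides a bounded function $\chi\in C^{1,1}$ such that
\begin{equation}\label{eq:chiexp}
\begin{gathered}
\Delta\chi\ge cw,\qquad|\nabla\chi(x)-\nabla\chi(y)|\le C|x-y|\,(w(x)+w(y)),\\
|\chi|\le Cs^2w\ \text{ on }\Omega,\qquad|1-\chi|\le C(1+\varrho/s)^{-1/2}.
\end{gathered}
\end{equation}
The last two bounds give \eqref{eq:flat} as before.

We need a similar bound for $\phi$. If $y\notin\Omega$ and $\nabla\phi(x)\ne\nabla\phi(y)$, then $\varrho(y)\le s/2+|x-y|$. Hence
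\[
|\nabla\phi(x)-\nabla\phi(y)|\le Cs^{-2}|x-y|\le C|x-y|(1+|x-y|)^{5/2}w(y).
\]
Put $\tilde J(z)=(1+|z|)^{5/2}J(z)$. Then the double integral in \eqref{eq:weak} for $\chi$, and its part outside $\Omega\times\Omega$ for $\phi$, are both bounded by $C\int w\rho\,(\tilde J*\rho)$.

For large $s$, the function $\log w$ is $\kappa'$-Lipschitz. Moreover $e^{\kappa'|z|/m'}\tilde J\in L^1$, because $\kappa'<m'\kappa$. Young's convolution inequality gives $\|w^{1/m'}(\tilde J*\rho)\|_{L^{m'}}\le C\|w^{1/m'}\rho\|_{L^{m'}}$. So for every $\lambda>0$,
\[
\int w\rho\,(\tilde J*\rho)\le\lambda\int w\rho^m+C_\lambda\int w\rho^{m'} .
\]
Now $m'>m$, and $\rho=o(1)$ on $\{\varrho\ge3\eta s\}$. Therefore
\[
\int w\rho^{m'}\le o(1)\int w\rho^m+Ce^{-\kappa'(\theta-3\eta)s}.
\]
By \eqref{eq:eta} and (E), the last term is $o(\bar\omega/s)$. Taking $\lambda$ small and applying \eqref{eq:weak} to $\chi$, we obtain \eqref{eq:smallpressure} for the present weight. Since $|\Delta\phi|\le Cw$, the same estimates then give \eqref{eq:force}.

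\smallskip\noindent\textit{Step 4: Each stage lowers the variance of the groups.}
For $i\ne l$ let
\[
a_{il}=\iint_{B^i\times B^l}\omega(|x-y|)\rho(x)\rho(y),\qquad F_{il}=-\iint_{B^i\times B^l}\nabla W(x-y)\rho(x)\rho(y).
\]
The balls are at distance at least $(1-2\theta)s\to\infty$, so Assumption~\ref{ass:att} applies. It gives
\[
F_{il}=-F_{li},\qquad|F_{il}|\le a_{il},\qquad F_{il}\cdot(z_l-z_i)\ge c_1s\,a_{il}.
\]
For a closest pair, \eqref{eq:Mstar} gives $a_{il}\ge M_*^2\bar\omega$. For $i$ and $l$ in different groups, $a_{il}=o(\bar\omega)$. Summing over unordered pairs in the same group, define
\[
\cA(t)=\frac1s\int_{t_j}^t\sum a_{il}\ \ge\ M_*^2\,(t-t_j)\frac{\bar\omega}s .
\]

Along a subsequence, $\int\zeta_i\rho(t_j)\to M_i\ge M_*$. Let $\bar z_i$ be the barycentre of the group of $i$, with weights $M_l$, and put
\[
\cV(z)=\sum_iM_i|z_i-\bar z_i|^2,\qquad P_i(t)=\int\zeta_i\,\frac{x-z_i}s\,\rho(t).
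\]
By \eqref{eq:nomiddle}, $P_i(t_j)=o(1)$. So \eqref{eq:force} yields
\begin{equation}\label{eq:P}
\sum_i\frac{z_i-\bar z_i}s\cdot P_i\le-c_1\cA+o(1)(1+\cA),\qquad\sum_i|P_i|\le2\cA+o(1)(1+\cA).
\end{equation}
The left-hand side of the first inequality is bounded. Hence $\cA$ is bounded, $t_j'$ is finite, and the errors in \eqref{eq:force} and \eqref{eq:P} are $o(1)$. In particular $\int\zeta_i\rho(t_j')\to M_i$.

Choose $z_i'\in Z(t_j')\cap B_{2\eta s}(z_i)$. All of $Z(t_j')$ is within $R_0$ of these points, so \eqref{eq:nomiddle} gives
\[
P_i(t_j')=M_i\,\frac{z_i'-z_i}s+o(1).
\]
By the definition of $t_j'$ and Lemma~\ref{lem:local}(c), we have $|z_i'-z_i|\ge\eta s/2$ for some $i$. The second inequality in \eqref{eq:P} then gives $\cA(t_j')\ge M_*\eta/5$ for large $j$. A barycentre minimises the weighted sum of squared distances, so
\[
\cV(z')-\cV(z)\le\sum_iM_i\big(2(z_i-\bar z_i)\cdot(z_i'-z_i)+|z_i'-z_i|^2\big)\le s^2\big((4\eta-2c_1)\cA(t_j')+o(1)\big).
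\]
With $c_0=c_1M_*\eta/10$, we conclude that for large $j$
\begin{equation}\label{eq:drop}
\cV(z')\le\cV(z)-c_0s^2 .
\end{equation}

\smallskip\noindent\textit{Step 5: Conclusion.}
Choose $\bar t_j\to\infty$ with $\ell(\bar t_j)\to\infty$. Put $s_j=\ell(\bar t_j)^{1/2}$ and $t_j=\sup\{t\le\bar t_j:\ell(t)\le s_j\}$. Then $t_j\to\infty$, $\ell(t_j)/s_j\to1$, and $\ell\ge s_j/2$ on $[t_j,\bar t_j]$.

Run one stage from $t_j$, another from $t_j'$, and so on, passing to a subsequence each time. The maximising points at the start of a stage are within $R_0$ of the final points $z_i'$ of the previous one. The groups remain the same, and by \eqref{eq:nomiddle} so do the masses $M_i$.

Initially $\cV\le C_0s_j^2$ for some $C_0$, and by \eqref{eq:drop} this bound persists. Since some group has two members, $\ell\le Cs_j$ throughout every stage, with $C$ independent of the stage. As $\ell(\bar t_j)=s_j^2$, the time $\bar t_j$ is not reached in any fixed number of stages. Every stage therefore starts with $s\ge s_j/2$ and lowers $\cV/s_j^2$ by at least $c_0/4-o(1)$. After finitely many stages $\cV$ is negative, which is absurd.
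\end{proof}

\section{Applications to specific PDE}\label{sec:examples}

In this section we apply the two theorems to the kernels listed in the introduction. We begin with two observations that hold for all of them.

\begin{proposition}\label{prop:criteria}
Let $\rho$ be a solution.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\cE=\emptyset$, then $\|\rho(t)-\cB_1(t)\|_{L^1}\to0$. This is the case whenever $x\cdot\nabla W(x)\le0$ almost everywhere.
\item If $E(\rho(t))\le E(\rho(0))<0$ for almost every $t$, then $M_\infty<1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (a) follows from Theorem~\ref{thm:main} and \eqref{eq:virial}. If $M_\infty=1$, then $\|\rho(t)\|_{L^\infty}\to0$. Since $W$ is locally integrable and vanishes at infinity, this implies $E(\rho(t))\to0$, which proves (b).
\end{proof}

\subsection{The Keller--Segel system with degradation}
For $\alpha,\kappa>0$, consider
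\begin{equation}\label{eq:KS}
\partial_t\rho=\Delta\rho^m-\alpha\nabla\cdot(\rho\nabla c),\qquad-\Delta c+\kappa^2c=\rho .
\end{equation}
This is \eqref{eq:AD} with $W$ a negative multiple of the Bessel potential. Let $m>2-2/d$, and let $\rho_0$ be a bounded probability density with finite second moment. Then there is a global, uniformly bounded weak solution satisfying the energy dissipation inequality \cite{Sug06,BRB11}.

\begin{proposition}
Let $2-2/d<m<2$, and let $\rho$ be this solution. Either $\|\rho(t)-\cB_1(t)\|_{L^1}\to0$, or there is $M_\infty<1$ such that
\[
\lim_{t\to\infty}\ \inf_{Q,\,x_0}\|\rho(t)-\cB_{M_\infty}(t)-Q(\cdot-x_0)\|_{L^1}=0,
\]
where $x_0$ ranges over $\R^d$ and $Q$ over the radially non-increasing stationary states of mass $1-M_\infty$. The second alternative holds if $E(\rho_0)<0$.
\end{proposition}

\begin{proof}
The kernel satisfies Assumption~\ref{ass:W} for every $k$. It satisfies (E) because $\omega(s)$ is comparable to $s^{-(d-1)/2}e^{-\kappa s}$ for large $s$. We apply Theorem~\ref{thm:one} and Proposition~\ref{prop:criteria}(b).

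By \cite[Theorem 2.2]{CHVY19}, bounded stationary states are radially non-increasing up to a translation whenever the kernel is radial, $C^1$ with positive radial derivative away from the origin, no more singular than the Newtonian kernel, and bounded with bounded gradient at infinity. The kernel of \eqref{eq:KS} has these properties.
\end{proof}

\subsection{Repulsive-attractive swarming models}
The Morse potential
\[
W(x)=C_re^{-|x|/l_r}-C_ae^{-|x|/l_a},\qquad C_r,C_a>0,\quad 0<l_r<l_a,
\]
satisfies Assumption~\ref{ass:W}, and satisfies (E) with $\kappa=1/l_a$. When it has a repulsive core, the symmetry theorem of \cite{CHVY19} does not apply. Theorem~\ref{thm:one} needs no knowledge of the stationary states. It shows that, for every $1<m<2$, the part of the swarm that does not disperse stays together and approaches the set of stationary states.

By (P), the same holds for any even $W\in W^{1,1}_{\rm loc}$ that equals a negative multiple of $|x|^{-k}$ outside a ball, with $k>d(m-1)$.

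\subsection{Kernels of finite range}
Let $W$ be even, Lipschitz and compactly supported. Examples are the multidimensional versions of the bounded confidence kernels in \cite{CGW23}, and anisotropic or sign-changing adhesion kernels. Here Assumption~\ref{ass:W} holds for every $k$. Theorem~\ref{thm:main} shows that the clusters remain within distance $o(t^\gamma)$ of the origin for every $\gamma>0$, while the rest of the mass spreads at the rate $t^\beta$ with the Barenblatt profile. In particular, the spreading part becomes radially symmetric however anisotropic the interaction is.

\appendix

\section{The chain rule}\label{app:chain}

\begin{lemma}
Let $\Psi(\sigma,x,t)$ be locally Lipschitz and compactly supported in $x$, with $\partial_\sigma\Psi$ locally Lipschitz. Then, in distributions on $(0,\infty)$,
\begin{equation}\label{eq:chain}
\ddt\int\Psi(\rho,x,t)=\int(\partial_t\Psi)(\rho,x,t)+\int\rho v\cdot\nabla\big[(\partial_\sigma\Psi)(\rho,x,t)\big].
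\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $\Psi=\zeta(x)^2F(\sigma)$, with $\zeta\in C_c^\infty$ and $F'$ a Lipschitz nondecreasing function of $\sigma^m$. Then \eqref{eq:chain} is the standard integration by parts formula for degenerate parabolic equations \cite{AL83,Car99}. We use it with $F'(\sigma)=(\sigma^{2-m}-\eps^{2-m})_+$, for which
\[
\rho v\cdot\nabla F'(\rho)=(2-m)\mathbf 1_{\{\rho>\eps\}}\big(\rho^{2-m}b\cdot\nabla\rho-m|\nabla\rho|^2\big).
\]
Since $\rho$ and $b$ are bounded, letting $\eps\to0$ gives $\nabla\rho\in L^2_{\rm loc}$. We also have $\partial_t\rho=-\nabla\cdot(\rho v)$ with $\rho v\in L^2$. The general formula now follows by mollifying $\rho$ in $x$.
\end{proof}

We used two limiting cases of \eqref{eq:chain}.

In Lemma~\ref{lem:drift}, replace $\rho^\nu$ by $(\rho^\nu-\eps^\nu)_+$. A cutoff at spatial infinity can be removed because $\rho v\in L^1(\R^d\times I)$. The stated inequality then follows, in integrated form, by monotone convergence as $\eps\to0$.

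In Lemma~\ref{lem:baren}, replace $p(g)$ by $p(\max\{g,\eps\})$. Dominated convergence applies because $\sqrt\rho\,\nabla p(\rho)=\sqrt\rho\,(b-v)$ is square integrable on bounded time intervals.

\section{Subharmonic test functions}\label{app:barrier}

\begin{lemma}\label{lem:B1}
There is $\Lambda\ge8$ for which a function $\chi$ as in \eqref{eq:chi} exists. The constants depend only on $d$, $k$ and $N_*$.
\end{lemma}

\begin{proof}
By scaling we take $r=1$. Let $f$ be the radial $C^2$ function that vanishes on $B_1$ and solves
\[
\Delta f=c\min\{(|x|-1)^k,(|x|-1)^{-5/2}\}\qquad\text{for }|x|>1 .
\]
Its radial derivative is comparable to $(|x|-1)^{k+1}$ for $|x|\le2$. Since $d>5/2$, it is comparable to $|x|^{-3/2}$ for $|x|\ge2$. So $f$ is bounded, and we choose $c$ so that $f\to1$ at infinity. Then $f$ is comparable to $(|x|-1)^{k+2}$ for $1\le|x|\le2$, and $1-f$ is comparable to $(1+|x|)^{-1/2}$. It follows that
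\begin{equation}\label{eq:f}
|\nabla^2f|\le C\Delta f,\qquad|\nabla f|^2\le Cf(1-f)\Delta f .
\end{equation}

Put $f_i=f(\cdot-z_i)$ and $\chi=\prod_if_i$. Outside $\Omega$, let $h_i=\Delta f_i/f_i$. Then
\[
\frac{\Delta\chi}\chi=\sum_ih_i+\sum_{i\ne l}\nabla\log f_i\cdot\nabla\log f_l .
\]
At each point, and for $i\ne l$, one of $1-f_i$ and $1-f_l$ is at most $C\Lambda^{-1/2}$. By \eqref{eq:f},
\[
|\nabla\log f_i|\,|\nabla\log f_l|\le C\Lambda^{-1/4}(h_i+h_l).
\]
For large $\Lambda$ we obtain $\Delta\chi\ge\frac12\chi\sum_ih_i$ and $|\nabla^2\chi|\le C\chi\sum_ih_i$.

It remains to compare $\chi\sum_ih_i$ with $w$. If $z_i$ is a nearest centre, then $\chi h_i$ is comparable to $w$. For $l\ne i$ we have $\chi h_l\le f_i\Delta f_l\le Cw$. Indeed, $f_i\le CD^{k+2}$ when $D\le1$, and $\Delta f_l\le\Delta f_i$ when $D\ge1$. The same two cases give $|\nabla_{z_l}\chi|\le CDw$ for every $l$. Finally, $1-\chi\le\sum_i(1-f_i)\le C(1+D)^{-1/2}$.
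\end{proof}

\begin{lemma}\label{lem:B2}
Let $0<\theta<1/2$ and $\kappa'>0$. Let $z_1,\dots,z_N$, with $N\le N_*$, have mutual distances at least $s$. Let $\Omega=\bigcup_i\overline{B_{\theta s}(z_i)}$, and let $w$ be given by \eqref{eq:wexp}. Then there is $\chi\in C^{1,1}$ satisfying \eqref{eq:chiexp}, with constants independent of $s$ and of the points.
\end{lemma}

\begin{proof}
We first construct a function outside $\Omega$, measuring lengths in units of $s$. Let $u$ be harmonic in $\Omega^c$, zero on $\partial\Omega$, and tending to $1$ at infinity. By the maximum principle,
\[
0\le1-u\le\sum_i\big(\theta/|x-z_i|\big)^{d-2}.
\]
There are at most $N_*$ balls, and the gaps between them are at least $1-2\theta$. Elliptic estimates therefore give $|\nabla^lu|\le C\varrho^{2-d-l}$ for $l=1,2$, up to the boundary. We have $u\ge1/2$ where $\varrho$ is large. So Harnack's inequality and Hopf's lemma give $|\nabla u|\ge c$ on a layer $\{\theta\le\varrho\le\theta+2c_2\}$, with $\theta+2c_2<1/2$. All these constants are uniform.

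Let $\psi$ be a smooth function of $\varrho$ that vanishes for $\varrho\le\theta+c_2$ and equals $1$ for $\varrho\ge\theta+2c_2$. Set $\chi_0=0$ on $\Omega$, and
\[
\chi_0=u^2-\eps_1\psi\sum_i|x-z_i|^{-1/2}\qquad\text{on }\Omega^c.
\]
Then $\chi_0\in C^{1,1}$. We have $\Delta u^2=2|\nabla u|^2$ and $-\Delta|x|^{-1/2}=\frac12(d-\frac52)|x|^{-5/2}$. Hence $\Delta\chi_0\ge c\varrho^{-5/2}$ on $\Omega^c$ if $\eps_1$ is small.

We return to the original units. Define $h$ by $h(0)=h'(0)=0$ and $h''(\sigma)=s^{-2}e^{-\kappa'(\theta s-\sigma)_+}$. Since $h''$ is nondecreasing, $h'\le\sigma h''$ and $h\le\sigma^2h''$. So the Hessian of $h(|x|)$ has eigenvalues in $[0,h'']$ and trace at least $h''$. With the cutoffs $\zeta_i$ from the proof of Theorem~\ref{thm:one}, put
\[
\chi=\chi_0+\eps_2\sum_i\zeta_i\,h(|x-z_i|).
\]
The terms of $\Delta\chi$ that contain derivatives of $\zeta_i$ are $O(\eps_2s^{-2})$, and they are supported where $\Delta\chi_0\ge cs^{-2}$. For small $\eps_2$ we therefore have
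\[
\Delta\chi\ge cw,\qquad|\nabla^2\chi|\le Cw,\qquad|\nabla\chi|\le C(s+\varrho)w,
\]
as well as the last two bounds in \eqref{eq:chiexp}.

It remains to bound $\nabla\chi(x)-\nabla\chi(y)$. Let $c_3=(1-2\theta)/4$. If $|x-y|\ge c_3(s+\varrho(x))$, then also $s+\varrho(y)\le C|x-y|$, and the bound on $\nabla\chi$ suffices.

Otherwise it is enough to show that $w\le C(w(x)+w(y))$ on the segment $[x,y]$. The factor $(1+\varrho/s)^{-5/2}$ is comparable to a constant on this segment, so the claim holds if an endpoint lies outside $\Omega$. If both endpoints lie in $\Omega$, they lie in the same ball. Then $\varrho\le\max\{\varrho(x),\varrho(y)\}$ on the segment by convexity, and the claim holds again.
\end{proof}

\begin{thebibliography}{CHVY19}

\bibitem[AGS08]{AGS08} L.~Ambrosio, N.~Gigli, G.~Savar\'e, \emph{Gradient flows in metric spaces and in the space of probability measures}, 2nd ed., Birkh\"auser, 2008.

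\bibitem[AL83]{AL83} H.~W.~Alt, S.~Luckhaus, Quasilinear elliptic-parabolic differential equations, \emph{Math. Z.} 183 (1983).

\bibitem[BC26]{BC26} F.~Buseghin, C.~Collot, Determination of the long-time dynamics for the 2D Keller--Segel equation at critical mass, arXiv:2606.20866.

\bibitem[BCL09]{BCL09} A.~Blanchet, J.~A.~Carrillo, Ph.~Lauren\c cot, Critical mass for a Patlak--Keller--Segel model with degenerate diffusion in higher dimensions, \emph{Calc. Var. Partial Differential Equations} 35 (2009).

\bibitem[Bed11a]{Bed11a} J.~Bedrossian, Intermediate asymptotics for critical and supercritical aggregation equations and Patlak--Keller--Segel models, \emph{Commun. Math. Sci.} 9 (2011).

\bibitem[Bed11b]{Bed11b} J.~Bedrossian, Global minimizers for free energies of subcritical aggregation equations with degenerate diffusion, \emph{Appl. Math. Lett.} 24 (2011).

\bibitem[Bed15]{Bed15} J.~Bedrossian, Large mass global solutions for a class of $L^1$-critical nonlocal aggregation equations and parabolic-elliptic Patlak--Keller--Segel models, \emph{Comm. Partial Differential Equations} 40 (2015).

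\bibitem[BFH14]{BFH14} M.~Burger, R.~Fetecau, Y.~Huang, Stationary states and asymptotic behavior of aggregation models with nonlinear local repulsion, \emph{SIAM J. Appl. Dyn. Syst.} 13 (2014).

\bibitem[BJP02]{BJP02} J.~Busca, M.~A.~Jendoubi, P.~Pol\'a\v cik, Convergence to equilibrium for semilinear parabolic problems in $\R^N$, \emph{Comm. Partial Differential Equations} 27 (2002).

\bibitem[BRB11]{BRB11} J.~Bedrossian, N.~Rodr\'iguez, A.~L.~Bertozzi, Local and global well-posedness for aggregation equations and Patlak--Keller--Segel models with degenerate diffusion, \emph{Nonlinearity} 24 (2011).

\bibitem[Car99]{Car99} J.~Carrillo, Entropy solutions for nonlinear degenerate problems, \emph{Arch. Ration. Mech. Anal.} 147 (1999).

\bibitem[CGW23]{CGW23} J.~A.~Carrillo, R.~S.~Gvalani, J.~Wu, An invariance principle for gradient flows in the space of probability measures, \emph{J. Differential Equations} 345 (2023).

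\bibitem[CGYZ23]{CGYZ23} J.~A.~Carrillo, D.~G\'omez-Castro, Y.~Yao, C.~Zeng, Asymptotic simplification of aggregation-diffusion equations towards the heat kernel, \emph{Arch. Ration. Mech. Anal.} 247 (2023).

\bibitem[CHVY19]{CHVY19} J.~A.~Carrillo, S.~Hittmeir, B.~Volzone, Y.~Yao, Nonlinear aggregation-diffusion equations: radial symmetry and long time asymptotics, \emph{Invent. Math.} 218 (2019).

\bibitem[CT00]{CT00} J.~A.~Carrillo, G.~Toscani, Asymptotic $L^1$-decay of solutions of the porous medium equation to self-similarity, \emph{Indiana Univ. Math. J.} 49 (2000).

\bibitem[DYY22]{DYY22} M.~G.~Delgadino, X.~Yan, Y.~Yao, Uniqueness and nonuniqueness of steady states of aggregation-diffusion equations, \emph{Comm. Pure Appl. Math.} 75 (2022).

\bibitem[Fei97]{Fei97} E.~Feireisl, On the long time behaviour of solutions to nonlinear diffusion equations on $\R^N$, \emph{NoDEA Nonlinear Differential Equations Appl.} 4 (1997).

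\bibitem[Hed72]{Hed72} L.~I.~Hedberg, On certain convolution inequalities, \emph{Proc. Amer. Math. Soc.} 36 (1972).

\bibitem[HZ19]{HZ19} S.~Hwang, Y.~P.~Zhang, Continuity results for degenerate diffusion equations with $L^p_tL^q_x$ drifts, arXiv:1906.04961.

\bibitem[KS26]{KS26} G.~Karch, Y.~Soga, Aggregation--diffusion equations with regular or repulsive interactions: Gaussian and self-similar asymptotics, arXiv:2609.21456.

\bibitem[KY12]{KY12} I.~Kim, Y.~Yao, The Patlak--Keller--Segel model and its variations: properties of solutions via maximum principle, \emph{SIAM J. Math. Anal.} 44 (2012).

\bibitem[KZ18]{KZ18} I.~Kim, Y.~P.~Zhang, Regularity properties of degenerate diffusion equations with drifts, \emph{SIAM J. Math. Anal.} 50 (2018).

\bibitem[Lio84]{Lio84} P.-L.~Lions, The concentration-compactness principle in the calculus of variations. The locally compact case, part 1, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 1 (1984).

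\bibitem[Ott01]{Ott01} F.~Otto, The geometry of dissipative evolution equations: the porous medium equation, \emph{Comm. Partial Differential Equations} 26 (2001).

\bibitem[Shu21]{Shu21} R.~Shu, Equilibration of aggregation-diffusion equations with weak interaction forces, \emph{SIAM J. Math. Anal.} 53 (2021).

\bibitem[Sim97]{Sim97} L.~Simon, Schauder estimates by scaling, \emph{Calc. Var. Partial Differential Equations} 5 (1997).

\bibitem[Ste70]{Ste70} E.~M.~Stein, \emph{Singular integrals and differentiability properties of functions}, Princeton University Press, 1970.

\bibitem[Sug06]{Sug06} Y.~Sugiyama, Global existence in sub-critical cases and finite time blow-up in super-critical cases to degenerate Keller--Segel systems, \emph{Differential Integral Equations} 19 (2006).

\bibitem[Tao07]{Tao07} T.~Tao, A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations, \emph{Dyn. Partial Differ. Equ.} 4 (2007).

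\end{thebibliography}

\end{document}
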